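\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introtheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\eps{\varepsilon}
\newcommand\ex{\mathbf e}
\newcommand\ii{\mathrm i}
\DeclareMathOperator\mult{mult}

\begin{document}

\title{Seshadri constants on very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On abelian surfaces, Seshadri constants are governed by Pell equations and can be computed exactly. In dimension $g\ge 3$, the bound of Lazarsfeld and Bauer locates the Seshadri constant of a very general polarized abelian variety up to a factor of about four. We prove that for type $(1,\dots,1,d)$ it equals $(g!\,d)^{1/g}-O(d^{-2/g})$, with a corresponding estimate for every type and for several points with arbitrary multiplicities. For threefolds of type $(1,1,d)$ we obtain $L^3-90\le\eps(L)^3\le L^3$ for all $d$. The analogous estimate fails on surfaces, because of the Pell curves. The proof degenerates theta functions so that a fat point turns into many divisors on an elliptic curve, and then equalizes the degrees of these divisors by means of tournaments.
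\end{abstract}

%*****************************************************************************

\section*{Introduction}

Let $L$ be an ample line bundle on an abelian variety $A$ of dimension $g$, and let $E$ be the exceptional divisor of the blow-up of $A$ at a point. The \emph{Seshadri constant}
\[
\eps(L)=\max\{t\ge 0 \mid L-tE \text{ is nef}\}
\]
does not depend on the point, and it satisfies the volume bound $\eps(L)^g\le L^g$. If $L$ has type $(d_1,\dots,d_g)$, where $d_1\mid d_2\mid\dots\mid d_g$, then $L^g=g!\,d_1\cdots d_g$. General references are \cite[Chapt.~5]{PAG} and \cite{BL}.

For $g=2$ the picture is complete. Bauer and Szemberg \cite[Appendix]{Bauer98} found that Pell equations produce curves which keep $\eps(L)$ below $\sqrt{L^2}$ whenever this root is irrational. Bauer \cite{Bauer99} determined $\eps(L)$ in Picard number one, Bauer and Schmidt \cite{BauerSchmidt} treated principally polarized surfaces with real multiplication, and Schmidt \cite{Schmidt} gave an algorithm for all abelian surfaces.

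For $g\ge3$ there are exact values in special cases, for instance on principally polarized threefolds \cite{BauerSzemberg}. But the basic problem, to find the Seshadri constant of a very general abelian variety of a given type, is open. To our knowledge, the best general lower bound in the literature is that of Lazarsfeld \cite{Laz96} and Bauer \cite[Thm.~1]{Bauer98},
\[
\eps(L)\ \ge\ \tfrac14\sqrt[g]{2L^g}\,.
\]
The volume bound is known to be attained by Kähler classes on sufficiently general non-algebraic tori \cite{EV,LW}. By recent work of OpenAI \cite{OAI} (see also \cite{Ito26}), the multipoint volume bound is attained on every polarized variety of dimension at least two, once the number of very general points is large compared with the degree. Neither result covers a single point of an abelian variety.

In this paper we remove the constant factor and bound the remaining error.

\begin{introtheorem}\label{thm:main}
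For every $g\ge3$ there is a constant $C_g$ such that a very general polarized abelian variety $(A,L)$ of any type $(d_1,\dots,d_g)$ satisfies
\[
0\ \le\ L^g-\eps(L)^g\ \le\ C_g\,d_{g-1}^3\,(L^g)^{1-3/g}\,.
\]
In particular, for type $(1,\dots,1,d)$ and $d\to\infty$ we have
\[
\eps(L)=\sqrt[g]{g!\,d}-O(d^{-2/g})\,.
\]
\end{introtheorem}

So for these types even the difference between the Seshadri constant and the volume bound tends to zero. The rate distinguishes higher dimensions from surfaces. If $2d+1$ is a square, then a very general abelian surface of type $(1,d)$ has $L^2-\eps(L)^2=2d/(2d+1)$ by \cite[Thm.~A.1]{Bauer98}. Hence Thm.~\ref{thm:main} is false for $g=2$: in large degree, the Pell curves have no counterpart of the same strength in dimension $g\ge3$.

Thm.~\ref{thm:main} is the one-point case of a nefness criterion that allows any number of points and any multiplicities.

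\begin{introtheorem}\label{thm:nef}
For every $g\ge3$ there is a constant $C_g'$ with the following property. Let $(A,L)$ be very general of type $(d_1,\dots,d_g)$, and let $E_1,\dots,E_r$ be the exceptional divisors over very general points. If $t_1,\dots,t_r$ are positive real numbers with
\[
\sum_{j=1}^r\Bigl(t_j^g+C_g'\,d_{g-1}^3\,(t_j+d_{g-1})^{g-3}\Bigr)\ \le\ L^g\,,
\]
then $L-\sum_j t_jE_j$ is nef.
\end{introtheorem}

The inequality $\sum_j t_j^g\le L^g$ is necessary for nefness. In dimension three the correction term does not depend on the multiplicities, and we make it explicit.

\begin{introtheorem}\label{thm:three}
On a very general abelian threefold of type $(1,1,d)$, blown up at very general points, $L-\sum_jt_jE_j$ is nef for all $t_j>0$ with $\sum_j(t_j^3+90)\le 6d$. In particular,
\[
6d-90\ \le\ \eps(L)^3\ \le\ 6d\,.
\]
\end{introtheorem}

Thus, for any given $t>0$, the sign of $(L-tE)^3$ decides whether $L-tE$ is ample, except for at most fifteen values of $d$. We do not prove that the volume bound is ever attained (see Conj.~\ref{conj:max}). Our estimates also say nothing when $L^g$ is small compared with $d_{g-1}^g$, as it is for principal polarizations.

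The proof has three steps. In Sect.~\ref{sec:theta} we let $A$ degenerate so that only an elliptic curve remains of its abelian part. The space $H^0(A,kL)$ becomes a sum of many copies of one linear series on this curve, and a fat point becomes a divisor for each copy. Jets are separated as soon as every one of these divisors has small enough degree. Their degrees depend on an ordering of the Fourier coefficients, which we are free to choose within certain limits. In Sect.~\ref{sec:sums} we determine how the degrees oscillate around their mean for the most obvious ordering. In Sect.~\ref{sec:balance} we construct an ordering that cancels the main term of the oscillation. This is the step that requires $g\ge3$. The theorems are deduced in Sect.~\ref{sec:proofs}.

Several ingredients have precedents. Degenerations with one-dimensional abelian part were used by Debarre, Hulek and Spandaw \cite{DHS} to study very ampleness. Jets of monomials are read as values of polynomials at the exponents in the work of Dumnicki \cite{Dum}. This device is combined with degenerating elliptic theta functions in OpenAI's proof of Nagata's conjecture (see the account in \cite{Ito26}). Ito \cite{Ito14} bounded Seshadri constants by toric degenerations. Our Lemma~\ref{lem:orient} is a variant of the theorems of Landau \cite{Landau} and Hakimi \cite{Hakimi} on score sequences. We include proofs of all the auxiliary statements that we need.

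The ground field is $\C$. ``Very general'' means outside a countable union of proper closed subvarieties of the parameter space. We write $y_+=\max(y,0)$, $\ex(z)=\exp(2\pi\ii z)$, and $n=g-1$.

%*****************************************************************************

\section{Jets of degenerating theta functions}\label{sec:theta}

We fix a type $(d_1,\dots,d_g)$ and an even integer $k>0$, and we put
\[
V=(\Z+\tfrac12)^n\,,\qquad \Gamma=kd_1\Z\times\dots\times kd_n\Z\,.
\]

\subsection{Weights}

\begin{definition}
A \emph{weight} is an injective function $\psi=Q+\phi\colon V\to\R$, where $Q$ is a positive definite quadratic form on $\R^n$ and $\phi$ is $\Gamma$-periodic. We say that $v'$ \emph{precedes} $v$ if $\psi(v')<\psi(v)$. We denote by $\rho_\psi(v)$ the least degree of a polynomial that vanishes at the finitely many points preceding $v$, but not at $v$.
\end{definition}

Injectivity can always be achieved by an arbitrarily small change of $Q$ and $\phi$. Indeed, two points that are incongruent modulo $\Gamma$ are separated by some $\phi$. Two distinct congruent points are not opposite, because $\Gamma\subset2\Z^n$, so they are separated by some $Q$. Thus only countably many hyperplanes in the space of pairs $(Q,\phi)$ have to be avoided.

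For each $v\in V$ we choose a polynomial $P_v$ of degree $\rho_\psi(v)$ as in the definition, with $P_v(v)=1$.

\begin{lemma}\label{lem:rho}
Let $\psi$ be a weight.
\begin{itemize}
\item[\rm(i)] The $P_v$ with $\rho_\psi(v)\le s$ form a basis of the space of polynomials of degree at most $s$.
\item[\rm(ii)] Let $B=B_1\times\dots\times B_n\subset V$ be a finite grid containing $v$, all of whose other points precede $v$. Then $\rho_\psi(v)\ge\sum_i(|B_i|-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The $P_v$ are linearly independent, since their first points of non-vanishing are distinct. In particular, only finitely many have degree at most $s$. A polynomial $P\ne0$ of degree at most $s$ has a first point of non-vanishing $v\in V$, and then $\rho_\psi(v)\le s$. The polynomial $P-P(v)P_v$ is zero or has a later first point of non-vanishing. After finitely many such steps we reach zero.

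(ii) This is the usual grid argument (cf.\ \cite{Alon}). The iterated divided difference
\[
P\ \mapsto\ \sum_{u\in B}P(u)\prod_{i=1}^n\ \prod_{y\in B_i\setminus\{u_i\}}(u_i-y)^{-1}
\]
kills every monomial in which, for some $i$, the $i$-th exponent is less than $|B_i|-1$. So it kills all polynomials of degree less than $\sum_i(|B_i|-1)$. It does not kill $P_v$.
\end{proof}

\subsection{A numerical criterion for nefness}

\begin{proposition}\label{prop:jets}
Let $m_1,\dots,m_r$ be positive integers. Suppose that there is a weight $\psi$ with
\begin{equation}\label{eq:criterion}
\sum_{j=1}^r\ \sum_{v\in v_0+\Gamma}\bigl(m_j-\rho_\psi(v)\bigr)_+\ <\ kd_g\qquad\text{for all }v_0\in V\,.
\end{equation}
Then there are a polarized abelian variety $(A,L)$ of type $(d_1,\dots,d_g)$ and points $p_1,\dots,p_r\in A$ for which the jet map
\begin{equation}\label{eq:jetmap}
H^0(A,kL)\ \longrightarrow\ \bigoplus_{j=1}^r\ kL\otimes\mathcal O_A/\mathfrak m_{p_j}^{m_j}
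\end{equation}
is surjective.
\end{proposition}

\begin{proof}
Let $D=\operatorname{diag}(d_1,\dots,d_g)$ and let $Z$ lie in the Siegel upper half space. The torus $A=\C^g/(\Z^g+ZD\Z^g)$ carries a line bundle $L$ of type $(d_1,\dots,d_g)$ such that the series
\[
\theta_{u_0}(w)=\sum_{u\in u_0+kD\Z^g}\ex\Bigl(\frac{u^TZu}{2k}+u\cdot w\Bigr)\,,\qquad u_0\in\Z^g\,,
\]
are sections of $kL$ (see \cite[Chapt.~3 and 8]{BL}). For $h=(\frac12,\dots,\frac12,0)$, the same formula defines functions
\[
\theta_{u_0+h}(w)=\ex\Bigl(\frac{h^TZh}{2k}+h\cdot w\Bigr)\,\theta_{u_0}\Bigl(w+\frac{Zh}{k}\Bigr)\,.
\]
They differ from the $\theta_{u_0}$ by a common translation and a common nowhere vanishing factor. So it suffices to prove surjectivity for the span of the $\theta_{u_0+h}$.

Choose real numbers $\xi_1,\dots,\xi_n,z_1,\dots,z_r$ which together with $1$ are linearly independent over $\Q$. Write $\psi=Q+\phi$, identify $Q$ with its symmetric matrix, and put
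\[
Z=\begin{pmatrix}\frac{\ii kT}{\pi}Q&\xi\\ \xi^T&\ii\end{pmatrix}\qquad\text{for }T>0\,.
\]
Let $H$ be the span of the functions
\[
z\ \mapsto\sum_{l\in l_0+kd_g\Z}\ex\Bigl(\frac{\ii l^2}{2k}+lz\Bigr)\,,\qquad l_0\in\Z\,.
\]
This is the space of sections of a line bundle of degree $kd_g$ on the elliptic curve $\C/(\Z+\ii d_g\Z)$. Write $w=(y,z)\in\C^n\times\C$, and let $\bar v$ be the class of $v$ in $V/\Gamma$. The span of the $\theta_{u_0+h}$ consists of the functions
\[
\theta(y,z)=\sum_{v\in V}\exp\bigl(-T\psi(v)\bigr)\,\ex(v\cdot y)\,f_{\bar v}\Bigl(z+\frac{\xi\cdot v}{k}\Bigr)\,,\qquad (f_{\bar v})\in H^{V/\Gamma}\,.
\]
Here the periodic part $\phi$ merely rescales the $f_{\bar v}$.

We take jets at the points $(0,z_j)$. By Lemma~\ref{lem:rho}(i), the operators
\[
P_v\Bigl(\frac{\partial_y}{2\pi\ii}\Bigr)\,\partial_z^{\,l}\,,\qquad v\in V,\quad 0\le l<m_j-\rho_\psi(v)\,,
\]
form a basis of the constant coefficient differential operators of order less than $m_j$. Apply such an operator to $\theta$ at $(0,z_j)$ and multiply by $\exp(T\psi(v))$. The result is
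\[
\sum_{v'\in V}P_v(v')\,\exp\bigl(-T(\psi(v')-\psi(v))\bigr)\,f^{(l)}_{\bar v'}\Bigl(z_j+\frac{\xi\cdot v'}{k}\Bigr)\,.
\]
The terms in which $v'$ precedes $v$ vanish, and the functions $f^{(l)}_{\bar v'}$ are bounded on $\R$. By dominated convergence, the sum tends to $f^{(l)}_{\bar v}(z_j+\xi\cdot v/k)$ as $T\to\infty$.

So the rescaled jet maps converge to a direct sum, indexed by $V/\Gamma$, of restriction maps from $H$ to effective divisors on the elliptic curve. The points $z_j+\xi\cdot v/k$ are pairwise distinct on this curve, and the degrees of the divisors are the left-hand sides of \eqref{eq:criterion}. By Riemann--Roch, each restriction map is surjective. Hence the jet map is surjective for large $T$.
\end{proof}

\begin{corollary}\label{cor:nef}
Let $t_1,\dots,t_r>0$. Suppose that for every large even $k$ there is a weight satisfying \eqref{eq:criterion} with $m_j=\lfloor kt_j\rfloor-n$. Then $L-\sum_jt_jE_j$ is nef for very general $(A,L)$ and very general points.
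\end{corollary}

\begin{proof}
Surjectivity of \eqref{eq:jetmap} is a Zariski open condition in the irreducible family of $r$-pointed polarized abelian varieties of the given type. For a very general member it therefore holds for all large even $k$.

Let $C$ be an irreducible curve through one of the points, say $p_1$. There is a section of $kL$ that vanishes to order at least $m_j-1$ at every $p_j$, and whose term of degree $m_1-1$ at $p_1$ does not vanish identically on the reduced tangent cone of $C$. This section does not vanish on $C$, so $k\,L\cdot C\ge\sum_j(m_j-1)\mult_{p_j}C$. Letting $k\to\infty$ gives $L\cdot C\ge\sum_jt_j\mult_{p_j}C$. On all other curves of the blow-up, the class has positive degree.
\end{proof}

%*****************************************************************************

\section{The distribution of the vanishing conditions}\label{sec:sums}

From now on $n\ge2$. All constants implied by the $O$-notation depend only on $n$. We rescale by $\kappa=kd_n$ and put
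\[
a_i=\frac{d_i}{d_n}\,,\qquad a=a_1\cdots a_n\,,\qquad \Lambda=\prod_{i=1}^na_i\Z\,,\qquad \Pi=\prod_{i=1}^n\Bigl[-\frac{a_i}2,\frac{a_i}2\Bigr]\,.
\]
Thus $\Gamma=\kappa\Lambda$, we have $a_i\le1$, and every $a_i$ is an integer multiple of $a_1$. We write $\|u\|=\sum_i|u_i|$.

For a weight close to $\sum_iv_i^2$, Lemma~\ref{lem:rho}(ii) gives $\rho_\psi(v)\ge2\|v\|-n$ in the relevant range. This leads to the function
\[
F_\tau(x)=\sum_{\lambda\in\Lambda}\bigl(\tau-2\|x+\lambda\|\bigr)_+\,,\qquad x\in\Pi,\ \tau>0\,,
\]
which satisfies
\begin{equation}\label{eq:mean}
\int_\Pi F_\tau=\int_{\R^n}(\tau-2\|u\|)_+\,du=\frac{\tau^g}{g!}\,.
\end{equation}
If $F_\tau$ were constant, then Cor.~\ref{cor:nef} would give the volume bound. In this section we find the main term of its oscillation.

Let $\{y\}$ be the fractional part of $y$, and let
\[
b(y)=\tfrac12\bigl(\{y\}^2-\{y\}+\tfrac16\bigr)\,.
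\]
This function is even and $1$-periodic, has mean zero and Lipschitz constant $\frac12$, and takes its values in $[-\frac1{24},\frac1{12}]$. We define
\[
\beta_\tau(x)=2^{-n}\sum_{\sigma\in\{\pm1\}^n}b\Bigl(\frac{\tau/2-\sigma\cdot x}{a_1}\Bigr)
\]
and
\[
f_{1,\tau}(x)=4a_1\Bigl(b\Bigl(\frac{x_1}{a_1}\Bigr)-\beta_\tau(x)\Bigr)\,,\qquad
f_{i,\tau}(x)=4a_i\,b\Bigl(\frac{x_i}{a_i}\Bigr)\quad\text{for }i\ge2\,.
\]

Two kinds of lattice vectors need a name. We put
\[
\Lambda_i(\tau)=\{\lambda\in\Lambda\mid \lambda_i=0,\ \lambda_l\ne0\text{ for }l\ne i,\ 2\|\lambda\|\le\tau-n\}\,,\qquad N_i(\tau)=|\Lambda_i(\tau)|\,.
\]
We call $\lambda\in\Lambda$ \emph{exceptional} for $\tau$ if it has a zero coordinate, satisfies $2\|\lambda\|\le\tau+n$, and lies in no $\Lambda_i(\tau)$.

\begin{proposition}\label{prop:sums}
Let $\nu=\tau^{n-1}/(n-1)!$ and $M=(1+\tau)^{n-2}$. Then:
\begin{itemize}
\item[\rm(i)] $aN_i(\tau)=a_i\nu+O(M)$.
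\item[\rm(ii)] The number of exceptional vectors is $O(M/a)$.
\item[\rm(iii)] For all $x\in\Pi$ we have
\[
aF_\tau(x)=\frac{\tau^g}{g!}+\nu\sum_{i=1}^na_if_{i,\tau}(x)+O(M)\,.
\]
\end{itemize}
\end{proposition}

\begin{proof}
For a function $f$ on $[0,\infty)$ let
\[
(S_if)(y)=a_i\sum_{1\le l\le y/a_i}f(y-a_il)\,.
\]
In terms of Bernoulli polynomials we have
\[
S_i(y^q)=\frac{a_i^{q+1}}{q+1}\Bigl(B_{q+1}(y/a_i)-B_{q+1}(\{y/a_i\})\Bigr)\,.
\]
Since $a_i\le1$, this is, up to $O(1)$, a polynomial with bounded coefficients and leading term $y^{q+1}/(q+1)$. Moreover, $S_i$ takes $O((1+y)^q)$ to $O((1+y)^{q+1})$. In particular, for a set $J$ of $p\ge1$ indices,
\begin{equation}\label{eq:count}
\Bigl(\prod_{i\in J}S_i\Bigr)(1)=\frac{y^p}{p!}+O\bigl((1+y)^{p-1}\bigr)\,.
\end{equation}
Consider the vectors $\lambda\in\Lambda$ with support exactly $J$ and $2\|\lambda\|\le s$. By \eqref{eq:count} with $y=s/2$, their number, multiplied by $\prod_{i\in J}a_i$, is $s^p/p!+O((1+s)^{p-1})$. Taking $s=(\tau-n)_+$ and $s=\tau+n$ gives (i) and (ii).

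For (iii) we first study
\[
G(y)=\sum_{l_1,\dots,l_n\ge1}\Bigl(y-\sum_ia_il_i\Bigr)_+\,.
\]
For $y\ge0$ we have $aG=S_n\cdots S_2S_1(y)$ and
\[
S_1(y)=\frac{y^2}2-\frac{a_1y}2+\frac{a_1^2}{12}-a_1^2\,b(y/a_1)\,.
\]
As $a_i\in a_1\Z$, the operators $S_i$ commute with multiplication by $b(y/a_1)$. Applying $S_2,\dots,S_n$ and using \eqref{eq:count}, we get
\begin{equation}\label{eq:G}
aG(y)=P(y)-a_1^2\,b(y/a_1)\frac{y^{n-1}}{(n-1)!}+O\bigl((1+|y|)^{n-2}\bigr)\,,
\end{equation}
where $P$ is a polynomial with bounded coefficients and leading term $y^{n+1}/(n+1)!$. This remains true for $-n\le y\le0$, where all terms are bounded.

We now split $aF_\tau(x)$ into three parts. Below, ``const'' denotes a quantity that is independent of $x$.

The vectors without zero coordinates contribute $\sum_\sigma2aG(\tau/2-\sigma\cdot x)$. We insert \eqref{eq:G} and expand $P$ to second order at $\tau/2$. The linear terms cancel, and $\sum_\sigma(\sigma\cdot x)^2=2^n\sum_ix_i^2$. So this part is
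\[
\mathrm{const}+2\nu\sum_ix_i^2-4\nu a_1^2\beta_\tau(x)+O(M)\,.
\]

For $\lambda\in\Lambda_i(\tau)$ the number $\tau-2\|x+\lambda\|$ is non-negative. We pair $\lambda$ with $-\lambda$ and use (i). This shows that $\Lambda_i(\tau)$ contributes
\[
\mathrm{const}-2aN_i(\tau)|x_i|=\mathrm{const}-2\nu a_i|x_i|+O(M)\,.
\]

The term of an exceptional vector differs from its value at $x=0$ by at most $n$. By (ii), these vectors contribute $\mathrm{const}+O(M)$. All remaining terms vanish.

On $\Pi$ we have $4a_i^2b(x_i/a_i)=2x_i^2-2a_i|x_i|+a_i^2/3$. Adding the three parts therefore gives
\[
aF_\tau(x)=\mathrm{const}+\nu\sum_ia_if_{i,\tau}(x)+O(M)\,.
\]
Each $f_{i,\tau}$ has mean zero in the variable $x_i$, and $\Pi$ has volume $a$. By \eqref{eq:mean}, the constant is $\tau^g/g!+O(M)$.
\end{proof}

%*****************************************************************************

\section{Balancing the conditions by tournaments}\label{sec:balance}

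By Prop.~\ref{prop:sums}, the main term of the oscillation of $F_\tau$ is $\sum_iN_i(\tau)f_{i,\tau}$. We will remove it by reordering the points of the boxes $\Pi+\lambda$, $\lambda\in\Lambda_i(\tau)$, along the lines in the $i$-th direction. A weight cannot order these boxes independently, since its periodic part is the same on all of them. However, the mixed terms of the quadratic form tilt each box by a different amount, and this freedom turns out to be sufficient.

\subsection{Prescribing scores}

Consider a finite graph with vertex set $X$, possibly with multiple edges, but without loops. Suppose that each edge $\omega$ with ends $x,x'$ carries real numbers $c_\omega(x)=-c_\omega(x')$. Given $\varphi\colon X\to\R$, we say that $x$ \emph{wins} $\omega$ if
\[
\varphi(x)-\varphi(x')+c_\omega(x)>0\,,
\]
and that $\omega$ is a \emph{tie} if this number is zero.

\begin{lemma}\label{lem:orient}
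Let $s\colon X\to\R$ be a function such that, for every $U\subset X$, the sum $\sum_{x\in U}s(x)$ is at most the number of edges meeting $U$, with equality for $U=X$. Then there is a function $\varphi$ such that at every vertex $x$ the number of wins plus the number of ties is at least $s(x)$.
\end{lemma}

\begin{proof}
Consider the convex piecewise linear function
\[
\Phi(\varphi)=\sum_{\omega}\ \max_{x\in\omega}\Bigl(\varphi(x)+\tfrac12c_\omega(x)\Bigr)-\sum_{x\in X}s(x)\varphi(x)\,.
\]
It differs by a bounded amount from the function $\Phi_0$ obtained by setting all $c_\omega$ equal to zero. With $U_y=\{x\mid\varphi(x)>y\}$, the hypothesis gives
\[
\Phi_0(\varphi)=\int_\R\Bigl(\#\{\text{edges meeting }U_y\}-\sum_{x\in U_y}s(x)\Bigr)\,dy\ \ge\ 0\,.
\]
So $\Phi$ is bounded below. Being a maximum of finitely many affine functions, it attains its minimum. At a minimum, the right derivative with respect to $\varphi(x)$ is non-negative. This derivative is the number of wins and ties at $x$, minus $s(x)$.
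\end{proof}

The scores that we want to prescribe come from the functions
\[
h_{i,\tau}(x)=f_{i,\tau}(x)+2|x_i|-\frac{a_i}2\,,\qquad x\in\Pi\,.
\]
The next lemma provides the hypothesis of Lemma~\ref{lem:orient} for them.

\begin{lemma}\label{lem:capacity}
Fix all coordinates except $x_i$, and regard $h_{i,\tau}$ as a function on $I=[-\frac{a_i}2,\frac{a_i}2]$. It has Lipschitz constant at most $4$ and integral zero. For every measurable $U\subset I$ of length $pa_i$ we have
\[
\int_Uh_{i,\tau}\,dx_i\ \le\ \tfrac12\,a_i^2\,p(1-p)\,.
\]
\end{lemma}

\begin{proof}
For $|y|\le\frac12$ we have $4b(y)+2|y|-\frac12=4b(y+\frac12)$. Hence
\[
h_{1,\tau}=4a_1\Bigl(b\Bigl(\frac{x_1}{a_1}+\frac12\Bigr)-\beta_\tau\Bigr)\,,\qquad h_{i,\tau}=4a_i\,b\Bigl(\frac{x_i}{a_i}+\frac12\Bigr)\quad\text{for }i\ge2\,.
\]
As a function of $x_1/a_1$, the function $\beta_\tau$ is an average of translates of $b$. This gives the first two assertions.

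The function $b$ decreases with the distance from $\Z$. So for $W\subset\R/\Z$ of measure $p$,
\[
\int_Wb\ \le\ \int_{-p/2}^{p/2}b=\frac{p(1-p)(2-p)}{24}\,.
\]
The same estimate for the complement of $W$ gives $-\int_Wb\le p(1-p)(1+p)/24$. Both bounds are non-negative, and their sum is $p(1-p)/8$. The last assertion follows.
\end{proof}

\subsection{Construction of the weight}

Let $X=\Pi\cap\kappa^{-1}V$. This is a grid with $K_i=\kappa a_i=kd_i$ points in the $i$-th direction. As $k$ is even, it lies in the interior of $\Pi$. Every $u\in\kappa^{-1}V$ can be written uniquely as $u=x+\lambda$ with $x\in X$ and $\lambda\in\Lambda$, so $X$ represents the classes in $V/\Gamma$. We put
\[
\ell_\lambda(x)=2\sum_{l:\ \lambda_l\ne0}|x_l+\lambda_l|
\]
and
\[
\Delta_\tau(x)=\sum_{\lambda\text{ exceptional for }\tau}\Bigl(\bigl(\tau-\ell_\lambda(x)\bigr)_+-\bigl(\tau-2\|x+\lambda\|\bigr)_+\Bigr)\,.
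\]
Each summand of $\Delta_\tau$ lies between $0$ and the number of zero coordinates of $\lambda$.

\begin{proposition}\label{prop:weight}
Let $\tau_1,\dots,\tau_r>0$, and suppose that the numbers $m_j=\lfloor\kappa\tau_j\rfloor-n$ are positive. Then there is a weight $\psi$ such that for all $x\in X$,
\[
\frac1\kappa\sum_{j=1}^r\ \sum_{v\in\kappa x+\Gamma}\bigl(m_j-\rho_\psi(v)\bigr)_+\ \le\ \sum_{j=1}^rT_{\tau_j}(x)+\frac3\kappa\sum_{j=1}^r\sum_{i=1}^nN_i(\tau_j)\,,
\]
where
\[
T_\tau(x)=F_\tau(x)-\sum_{i=1}^nN_i(\tau)f_{i,\tau}(x)+\Delta_\tau(x)+n\,.
\]
\end{proposition}

\begin{proof}
Choose real numbers $c_{il}$, $1\le i<l\le n$, that are linearly independent over $\Q$, and put $c_{li}=c_{il}$. For $\lambda\in\Lambda$ with $\lambda_i=0$ let $\mu_i(\lambda)=\sum_{l\ne i}c_{il}\lambda_l$. Since $\Lambda\subset\Q^n$, these numbers are pairwise distinct for fixed $i$.

\emph{Step 1: the tournaments.}
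An \emph{$i$-line} is a subset of $X$ obtained by fixing all coordinates except the $i$-th. For every $j$, every $i$, every $\lambda\in\Lambda_i(\tau_j)$ and every $i$-line, we take one copy of the complete graph on this line. To its edge $\omega$ with ends $x,x'$ we attach
\[
c_\omega(x)=(x_i-x_i')\,\mu_i(\lambda)\,.
\]
Together these copies form a graph on $X$.

Let $\tilde h_{i,\tau}(x)$ be the average of $h_{i,\tau}$ over the segment of length $1/\kappa$ in the $i$-th direction with midpoint $x$. By Lemma~\ref{lem:capacity} we have $|\tilde h_{i,\tau}-h_{i,\tau}|\le2/\kappa$. By the same lemma, every subset $U$ of an $i$-line satisfies
\[
\sum_{x\in U}\Bigl(\frac{K_i-1}2+\kappa\,\tilde h_{i,\tau}(x)\Bigr)\ \le\ \frac{|U|(K_i-1)}2+\frac{|U|(K_i-|U|)}2\,,
\]
with equality if $U$ is the whole line. The right-hand side is the number of edges of the complete graph that meet $U$. Summing over all copies, we see that Lemma~\ref{lem:orient} applies to
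\[
s(x)=\sum_{j,i}N_i(\tau_j)\Bigl(\frac{K_i-1}2+\kappa\,\tilde h_{i,\tau_j}(x)\Bigr)\,.
\]
Let $\varphi$ be the resulting function on $X$.

If $\lambda$ has exactly one zero coordinate $\lambda_i$, let $\kappa R_\lambda(x)$ be the number of points $x'$ on the $i$-line through $x$ with
\begin{equation}\label{eq:win}
\varphi(x)-\varphi(x')+(x_i-x_i')\,\mu_i(\lambda)>0\,.
\end{equation}
For all other $\lambda$ put $R_\lambda(x)=0$. In either case $0\le R_\lambda(x)\le1$.

For fixed $j$, $i$, $x$ and $x'\ne x$, at most one $\lambda\in\Lambda_i(\tau_j)$ gives a tie, because the $\mu_i(\lambda)$ are distinct. So there are at most $rn\kappa$ ties at $x$, and $x$ wins at least $s(x)-rn\kappa$ edges. This gives
\begin{equation}\label{eq:R}
\sum_{j,i}\ \sum_{\lambda\in\Lambda_i(\tau_j)}R_\lambda(x)\ \ge\ \sum_{j,i}N_i(\tau_j)\Bigl(f_{i,\tau_j}(x)+2|x_i|-\frac3\kappa\Bigr)-rn\,.
\end{equation}

\emph{Step 2: the weight.}
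For $u=x+\lambda\in\kappa^{-1}V$ let
\[
\psi_0(u)=\sum_i(u_i^2-x_i^2)\,,\qquad \psi_1(u)=\sum_{i<l}c_{il}(u_iu_l-x_ix_l)+\varphi(x)\,.
\]
For small $\eta>0$, the function $\psi_0+\eta\psi_1$ of $v=\kappa u$ is the sum of a positive definite quadratic form and a $\Gamma$-periodic function. We claim that if $\eta$ is small enough, and if $\psi$ is a weight whose quadratic and periodic parts are close enough to those of $\psi_0+\eta\psi_1$, then
\begin{equation}\label{eq:rho}
\frac1\kappa\bigl(m_j-\rho_\psi(\kappa u)\bigr)_+\ \le\ \bigl(\tau_j-\ell_\lambda(x)-R_\lambda(x)\bigr)_+\qquad\text{for all }j\text{ and }u=x+\lambda\,.
\end{equation}

First we reduce to finitely many $u$. Fix a finite grid in $V$ with more than $\max_jm_j$ points in each direction. No non-zero polynomial of degree at most $\max_jm_j$ vanishes on it. The functions $\psi$ in question are uniformly bounded on this grid and tend to infinity uniformly. So outside a fixed finite set, every $\kappa u$ is preceded by the whole grid, and then the left-hand side of \eqref{eq:rho} is zero.

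Now fix $u=x+\lambda$. The function $u_l\mapsto u_l^2-x_l^2$ extends to a continuous even function on $\R$. It is zero for $|u_l|\le a_l/2$ and strictly increasing in $|u_l|$ beyond that. We define a grid $B=B_1\times\dots\times B_n\subset\kappa^{-1}V$ through $u$ as follows.
\begin{itemize}
\item If $\lambda_l\ne0$, then $B_l$ consists of $u_l$ and all elements of $\kappa^{-1}(\Z+\frac12)$ of smaller absolute value. Thus $|B_l|-1=2\kappa|u_l|-1$.
\item If $\lambda_i$ is the only zero coordinate of $\lambda$, then $B_i$ consists of $x_i$ and the $x_i'$ that satisfy \eqref{eq:win}. Thus $|B_i|-1=\kappa R_\lambda(x)$.
\item In all other cases $B_l=\{u_l\}$.
\end{itemize}
Let $u'\in B\setminus\{u\}$. If $u'_l\ne u_l$ for some $l$ with $\lambda_l\ne0$, then $\psi_0(u')<\psi_0(u)$. Otherwise $u'=x'+\lambda$ with $x'$ as in \eqref{eq:win}. In that case $\psi_0(u')=\psi_0(u)$, and $\psi_1(u)-\psi_1(u')$ is the left-hand side of \eqref{eq:win}, hence positive.

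Only finitely many pairs $u,u'$ occur. So we can choose first $\eta$ and then $\psi$ in such a way that $\kappa u'$ precedes $\kappa u$ for all of them. Lemma~\ref{lem:rho}(ii) then gives
\[
\rho_\psi(\kappa u)\ \ge\ \kappa\,\ell_\lambda(x)+\kappa R_\lambda(x)-n\,.
\]
Since $m_j\le\kappa\tau_j-n$, this proves \eqref{eq:rho}.

\emph{Step 3: summation.}
We compare the right-hand side of \eqref{eq:rho} with the term $(\tau_j-2\|x+\lambda\|)_+$ of $F_{\tau_j}(x)$.
\begin{itemize}
\item If $\lambda$ has no zero coordinate, they are equal.
\item If $2\|\lambda\|>\tau_j+n$, both vanish.
\item If $\lambda\in\Lambda_i(\tau_j)$, then both expressions in brackets are non-negative, and the difference is $2|x_i|-R_\lambda(x)$.
\item For the exceptional $\lambda$, the differences add up to at most $\Delta_{\tau_j}(x)$.
\end{itemize}
Summing \eqref{eq:rho} over $j$ and $\lambda$ and using \eqref{eq:R}, we obtain the assertion.
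\end{proof}

%*****************************************************************************

\section{Bounds for the Seshadri constant}\label{sec:proofs}

Let $t_1,\dots,t_r>0$ and put $\tau_j=t_j/d_n$, so that $\kappa\tau_j=kt_j$. The functions $T_{\tau_j}$ and the numbers $N_i(\tau_j)$ do not depend on $k$. Hence Prop.~\ref{prop:weight} and Cor.~\ref{cor:nef} show that $L-\sum_jt_jE_j$ is nef, for very general $(A,L)$ and very general points, provided that
\begin{equation}\label{eq:final}
\sum_{j=1}^r\ \max_{\Pi}T_{\tau_j}\ <\ \frac{d_g}{d_n}\,.
\end{equation}

\subsection{Arbitrary dimension}

\begin{proof}[Proof of Thm.~\ref{thm:nef}]
We use the notation of Prop.~\ref{prop:sums}. The functions $f_{i,\tau}$ are uniformly bounded, so parts (i) and (iii) give
\[
aF_\tau-\sum_iaN_i(\tau)f_{i,\tau}=\frac{\tau^g}{g!}+O(M)\,.
\]
By part (ii) we have $a\Delta_\tau=O(M)$. Moreover $an\le n=O(M)$, because $n\ge2$. So there is a constant $C_g'\ge1$ with
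\[
g!\,a\max_\Pi T_\tau\ <\ \tau^g+C_g'(1+\tau)^{g-3}\qquad\text{for all }\tau>0\,.
\]
We multiply by $d_n^g$, sum over $j$, and use the hypothesis:
\[
g!\,a\,d_n^g\sum_j\max_\Pi T_{\tau_j}\ <\ \sum_j\Bigl(t_j^g+C_g'd_n^3(t_j+d_n)^{g-3}\Bigr)\ \le\ L^g=g!\,a\,d_n^g\cdot\frac{d_g}{d_n}\,.
\]
This is \eqref{eq:final}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
Let $t_0=\sqrt[g]{L^g}$ and $C_g=2^{g-3}C_g'$. If $t_0^3\le C_gd_n^3$, the inequality is trivial. Otherwise $t_0>d_n$, and we define $t\in(0,t_0)$ by $t^g=L^g-C_gd_n^3t_0^{g-3}$. Since $t+d_n\le2t_0$, Thm.~\ref{thm:nef} with $r=1$ shows that $\eps(L)\ge t$, as claimed. The last assertion follows from
\[
t_0-\eps(L)\ \le\ \frac{L^g-\eps(L)^g}{t_0^{g-1}}\ \le\ \frac{C_gd_n^3}{t_0^2}\,.\qedhere
\]
\end{proof}

\subsection{Abelian threefolds}

\begin{proof}[Proof of Thm.~\ref{thm:three}]
Here $n=2$, $a_1=a_2=1$ and $\tau_j=t_j$. Since $\frac{44}3<\frac{90}6$, it suffices by \eqref{eq:final} to show that
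\begin{equation}\label{eq:three}
T_\tau(x)\ \le\ \frac{\tau^3}6+\frac{44}3\qquad\text{for all }\tau>0,\ x\in\Pi\,.
\end{equation}

Suppose first that $\tau<2$. Then $N_i(\tau)=0$, and $T_\tau(x)=2+\sum_\lambda(\tau-\ell_\lambda(x))_+$. The term of $\lambda=0$ is less than $2$. At most two other terms are non-zero, and each is at most $1$. So $T_\tau(x)\le6$.

Now let $\tau\ge2$, and put $w(y)=\frac1{12}-b(y)\in[0,\frac18]$. For $y\ge0$ we have
\[
G_1(y):=\sum_{l\ge1}(y-l)_+=\binom y2+w(y)
\]
and
\[
G(y)=\sum_{l_1,l_2\ge1}(y-l_1-l_2)_+=\binom y3+w(y)\Bigl(y-1+\frac{1-2\{y\}}3\Bigr)\,,
\]
because $G_1$ and $G$ interpolate the two binomial coefficients linearly between consecutive integers. Let
\[
y_\sigma=\frac\tau2-\sigma\cdot x\,,\qquad y_{i,\pm}=\frac\tau2-|x_i|\pm x_{3-i}\,.
\]
These eight numbers are non-negative, and
\[
F_\tau(x)=2\sum_\sigma G(y_\sigma)+2\sum_{i,\pm}G_1(y_{i,\pm})+\tau-2\|x\|\,.
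\]
The binomial coefficients and the term $\tau-2\|x\|$ add up to
\[
\frac{\tau^3}6+4\tau\bigl(b(x_1)+b(x_2)\bigr)-\frac\tau3\,.
\]
Furthermore $\sum_\sigma w(y_\sigma)=\frac13-4\beta_\tau(x)$. With $f=f_{1,\tau}+f_{2,\tau}$ we therefore get
\[
F_\tau(x)=\frac{\tau^3}6+\tau f(x)+2\sum_\sigma w(y_\sigma)\Bigl(-\sigma\cdot x-1+\frac{1-2\{y_\sigma\}}3\Bigr)+2\sum_{i,\pm}w(y_{i,\pm})\,.
\]
Since $|\sigma\cdot x|\le1$, the last two terms are at most $\frac13$ and $1$, respectively.

We have $N_1(\tau)=N_2(\tau)=N$, where $N=2\lfloor\tau/2\rfloor-2$. Thus $0\le\tau-N\le4$. Moreover $f\le4(\frac1{12}+\frac1{12}+\frac1{24})=\frac56$. It follows that
\[
F_\tau(x)-Nf(x)\ \le\ \frac{\tau^3}6+\frac{10}3+\frac43\,.
\]

It remains to bound $\Delta_\tau(x)$. The vector $\lambda=0$ contributes at most $2$. Any other exceptional vector lies on a coordinate axis. If it contributes, its non-zero coordinate is $\pm\lfloor\tau/2\rfloor$ or $\pm(\lfloor\tau/2\rfloor+1)$, and in the second case only one sign is possible for a given $x$. So each axis contributes at most $3$, and $\Delta_\tau(x)\le8$. Altogether
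\[
T_\tau(x)\ \le\ \frac{\tau^3}6+\frac{14}3+8+2\,,
\]
which is \eqref{eq:three}.
\end{proof}

\begin{remark}
The construction shows where surfaces behave differently. The oscillation of $F_\tau$ is shared among $N_i(\tau)$ tournaments on each line, whereas the loss from ties is that of a single tournament. For $g\ge3$ the number $N_i(\tau)$ grows like $\tau^{g-2}$, so the ties are negligible in comparison. For $g=2$ the only vector with a zero coordinate is $\lambda=0$, and the ties can cost as much as the whole oscillation. The Pell curves show that a loss of this order really occurs.
\end{remark}

In our argument, the ties and the exceptional vectors always leave a positive error, so it cannot give equality with the volume bound. We expect that in large degree this error comes from the method and not from a subvariety.

\begin{conjecture}\label{conj:max}
For every $g\ge3$ and every sufficiently large $d$, a very general polarized abelian variety of dimension $g$ and type $(1,\dots,1,d)$ has $\eps(L)=\sqrt[g]{g!\,d}$.
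\end{conjecture}

Small values of $d$ have to be excluded, since a very general principally polarized threefold has $\eps(L)=\frac{12}7<\sqrt[3]6$ by \cite{BauerSzemberg}.

%*****************************************************************************

\begin{thebibliography}{99}\footnotesize

\bibitem{Alon} N.~Alon: Combinatorial Nullstellensatz. Combin. Probab. Comput. 8 (1999), 7--29.

\bibitem{Bauer98} Th.~Bauer: Seshadri constants and periods of polarized abelian varieties. With an appendix by Th.~Bauer and T.~Szemberg. Math. Ann. 312 (1998), 607--623.

\bibitem{Bauer99} Th.~Bauer: Seshadri constants on algebraic surfaces. Math. Ann. 313 (1999), 547--583.

\bibitem{BauerSchmidt} Th.~Bauer, M.~Schmidt: Seshadri constants on principally polarized abelian surfaces with real multiplication. arXiv:2008.09216.

\bibitem{BauerSzemberg} Th.~Bauer, T.~Szemberg: Local positivity of principally polarized abelian threefolds. J. Reine Angew. Math. 531 (2001), 191--200.

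\bibitem{BL} Ch.~Birkenhake, H.~Lange: Complex abelian varieties. Second edition, Springer, 2004.

\bibitem{DHS} O.~Debarre, K.~Hulek, J.~Spandaw: Very ample linear systems on abelian varieties. Math. Ann. 300 (1994), 181--202.

\bibitem{Dum} M.~Dumnicki: Cutting diagram method for systems of plane curves with base points. Ann. Polon. Math. 90 (2007), 131--143.

\bibitem{EV} M.~Entov, M.~Verbitsky: Unobstructed symplectic packing for tori and hyper-Kähler manifolds. J. Topol. Anal. 8 (2016), 589--626.

\bibitem{Hakimi} S.~L.~Hakimi: On the degrees of the vertices of a directed graph. J. Franklin Inst. 279 (1965), 290--308.

\bibitem{Ito14} A.~Ito: Seshadri constants via toric degenerations. arXiv:1202.6664.

\bibitem{Ito26} A.~Ito: Nagata's conjecture and multipoint Seshadri constants via Newton--Okounkov bodies. arXiv:2612.12634.

\bibitem{Landau} H.~G.~Landau: On dominance relations and the structure of animal societies III. Bull. Math. Biophys. 15 (1953), 143--148.

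\bibitem{Laz96} R.~Lazarsfeld: Lengths of periods and Seshadri constants of abelian varieties. Math. Res. Lett. 3 (1996), 439--447.

\bibitem{PAG} R.~Lazarsfeld: Positivity in algebraic geometry I. Springer, 2004.

\bibitem{LW} F.~Luef, X.~Wang: Gaussian Gabor frames, Seshadri constants and generalized Buser--Sarnak invariants. arXiv:2107.04988.

\bibitem{OAI} OpenAI: Maximal Seshadri constants on arbitrary polarized surfaces; Maximal multipoint Seshadri constants in higher dimensions. Preprints, 2026, \texttt{github.com/openai/math}.

\bibitem{Schmidt} M.~Schmidt: Seshadri constants on abelian surfaces. arXiv:2204.06444.

\end{thebibliography}

\end{document}
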